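\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Erf}{\operatorname{Erf}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\partial_x}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\vn}[1]{|\!|\!|#1|\!|\!|}
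\allowdisplaybreaks

\begin{document}
\title{Boundary renormalisation of the KPZ equation\\ for general Lipschitz nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a weakly asymmetric growth equation on an interval, driven by a space-time mollification of white noise, with a Neumann or Dirichlet condition at each endpoint. The nonlinearity is a locally Lipschitz function of the slope, subject only to growth bounds and to the vanishing of the characteristic speed. For every continuous initial condition we prove convergence, globally in time, to the Hopf--Cole solution of the KPZ equation, and we compute the limiting boundary parameters. They depend on the whole nonlinearity, and are shifted even in some cases where the limiting equation is linear.

This extends the boundary renormalisation theorem of Gerencs\'er and Hairer, which treats the quadratic nonlinearity. For asymmetric mollifiers it also corrects the value of the boundary parameters in that theorem.
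\end{abstract}

\tableofcontents

\section{Introduction}

Solutions of the KPZ equation have no derivative, so Neumann conditions for it are usually interpreted through the Hopf--Cole transform \cite{CS}. Gerencs\'er and Hairer \cite{GH} discovered that this interpretation is sensitive to regularisation. If the noise is mollified in space and time and a Neumann condition is imposed classically, then the limit satisfies a Neumann condition with different parameters. Their theorem concerns the nonlinearity $(\dx u)^2$. Related effects for other equations are studied in \cite{GH2}.

Without a boundary, the precise nonlinearity is known to matter very little. Hairer and Quastel \cite{HQ} replaced $(\dx u)^2$ by $\eps^{-1}F(\sqrt\eps\dx u)$, with $F$ an even polynomial, and obtained the KPZ equation on the circle with an effective coupling constant. This was extended to even functions of class $C^{7+}$ in \cite{HX} and of class $C^{2+}$ in \cite{KZ,KWX}. Lipschitz functions were treated in \cite{GP,Y23}, for a regularisation with an explicit Gaussian invariant measure. In the presence of a boundary, convergence results are available for discrete models. These include exclusion processes \cite{CS,Par,GPS} and recursions with small noise \cite{Tang}. Closest to our problem is the recent work of Yang \cite{Y26} on lattice Ginzburg--Landau models on the half-line. It treats polynomial nonlinearities that preserve a product measure, assumes a bound on the density of the initial law, and obtains one particular boundary parameter.

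In this article we determine the boundary renormalisation for general $F$, in the setting of \cite{GH}. The microscopic slope $\sqrt\eps\dx u$ is of order one, and its law in a layer of width $\eps$ at the boundary differs from its law in the bulk. The mean growth speed in the layer therefore changes by an amount of order $\eps^{-1}$, which produces a Dirac mass in the limit. We show that this mass, together with an It\^o correction, accounts for the entire renormalisation. No invariant measure is used.

\subsection{Main result}

Let $D=[-1,1]$, let $\xi$ be space-time white noise on $\R^2$, and let $\rho\in C_c^\infty(\R^2)$ have integral one. Put $\xi_\eps=\rho_\eps*\xi$, where $\rho_\eps(t,x)=\eps^{-3}\rho(t/\eps^2,x/\eps)$. We study
\begin{equation}\label{e:main}
\partial_tu^\eps=\tfrac12\dx^2u^\eps+\eps^{-1}F(\sqrt\eps\dx u^\eps)-C_\eps+\xi_\eps
\quad\text{on }\R_+\times D,\qquad u^\eps(0,\cdot)=u_0 .
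\end{equation}
Each endpoint is either of Neumann type, where $\dx u^\eps(t,\pm1)=\hat b_\pm\in\R$, or of Dirichlet type, where $u^\eps(t,\pm1)=0$. The limit will be the Hopf--Cole solution of
\begin{equation}\label{e:KPZ}
\partial_tu=\tfrac12\dx^2u+\lambda(\dx u)^2+\nu\dx u+\xi,\qquad u(0,\cdot)=u_0,
\end{equation}
with $\dx u=b_\pm$ at Neumann endpoints and $u=0$ at Dirichlet endpoints. To define it, set $\mathsf e(u)=(e^{2\lambda u}-1)/(2\lambda)$, read as $u$ if $\lambda=0$. We require $Z=\mathsf e(u)$ to be the mild It\^o solution of
\[
\partial_tZ=\tfrac12\dx^2Z+\nu\dx Z+(1+2\lambda Z)\xi,
\]
with $\dx Z=b_\pm(1+2\lambda Z)$ at Neumann endpoints and $Z=0$ at Dirichlet endpoints.

Let $G_s$ be the centred Gaussian density of variance $s$, with $G_s=0$ for $s\le0$, and let $G_s'$ be its spatial derivative. With $\bar\rho(z)=\rho(-z)$, put
\[
R=\rho*\bar\rho,\qquad Q(s,y)=\int R(s',y')G_{|s-s'|}(y-y')\,ds'dy',\qquad\sigma^2=Q(0,0).
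\]
Then $Q$ is the covariance of the stationary slope of the linear equation on the whole line, for $\eps=1$. At distance $x$ from a Neumann wall on the right ($+$) or on the left ($-$), the slope has variance
\[
\sigma_\pm^2(x)=\Var\int_0^\infty\!\!\int_0^\infty\big(G_s'(x-y)+G_s'(x+y)\big)(\rho*\xi)(-s,\mp y)\,dy\,ds .
\]
Finally, for a standard Gaussian $g$, set $\Phi(m,v)=\E F(m+\sqrt v\,g)$ and $F_n=\partial_m^n\Phi(0,\sigma^2)$.

\begin{theorem}\label{thm:main}
Let $F$ be locally Lipschitz, with $F'$ of at most polynomial growth and $F_1=0$. If there is a Dirichlet endpoint, assume also that $F$ grows at most quadratically. Then there are constants $C_\eps$, depending only on $\eps$, $F$ and $\rho$, with the following property. For every $T>0$ and every $u_0\in C(D)$ vanishing at the Dirichlet endpoints, $u^\eps$ converges in probability, uniformly on $[0,T]\times D$, to the Hopf--Cole solution of \eqref{e:KPZ}. Here $\lambda=F_2/2$, the drift $\nu$ is given by \eqref{e:nu} below, and at a Neumann endpoint
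\begin{equation}\label{e:b}
b_\pm=\hat b_\pm\pm(\lambda+2\alpha_\pm),\qquad
\alpha_\pm=\int_0^\infty\big(\E F(\sigma_\pm(x)g)-\E F(\sigma g)\big)\,dx .
\end{equation}
If $\rho$ is even in $x$, then $\nu=0$ and $\alpha_+=\alpha_-$.
\end{theorem}

The link with \cite{GH} is through the two constants introduced there,
\[
a=\int R(s,y)\Big(\tfrac12-\tfrac12\Erf\tfrac{|y|}{\sqrt{2|s|}}-2|y|G_s(y)\Big)ds\,dy,\qquad
c=2\int R(s,y)\,yG_s(y)\,ds\,dy .
\]
In terms of these,
\begin{gather}
\nu=-2\lambda^2c+\sum_{n\ge2}\frac{F_{n+1}^2+F_nF_{n+2}}{n!}\int G_s'(y)Q(s,y)^n\,ds\,dy,\label{e:nu}\\
2\int_0^\infty(\sigma_\pm^2(x)-\sigma^2)\,dx=a-1\pm c .\label{e:mass}
\end{gather}

\begin{remark}
For $F(q)=q^2$ we get $\lambda=1$, $\nu=-2c$ and $b_\pm=\hat b_\pm\pm a+c$. Thus $u-cx+c^2t$ solves the KPZ equation without drift, with boundary data $\hat b_\pm\pm a$. The value stated in \cite[Thm~1.7]{GH} is $\hat b_\pm-c\pm a$. The two agree when $c=0$, but otherwise the term $-c$ has to be removed.

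This can be checked by duality. Reversing time turns the propagator of $e^{2u^\eps}$ into its adjoint, preserves $\hat b_\pm$ and $a$, and changes the sign of $c$. The adjoint of $\frac12\dx^2-2c\dx$ with the condition $f'=2b_\pm f$ is $\frac12\dx^2+2c\dx$ with $f'=2(b_\pm-2c)f$. Hence $b_\pm-c$ must be invariant under time reversal.
\end{remark}

\begin{remark}
The choice $F(q)=|q|$ is allowed, and gives $\lambda=(2\pi\sigma^2)^{-1/2}$ and $\alpha_\pm=\sqrt{2/\pi}\int_0^\infty(\sigma_\pm-\sigma)$. For $F(q)=q^4-6\sigma^2q^2$ one has $\lambda=0$ but $\alpha_\pm=3\int_0^\infty(\sigma_\pm^2-\sigma^2)^2>0$. The limit is then linear and its boundary condition is still renormalised.
\end{remark}

\begin{remark}
The condition $F_1=0$ holds for all even $F$, and it cannot be dropped. For $F(q)=q$ and two Neumann endpoints, the average of $u^\eps(1,\cdot)$ against the probability density proportional to $e^{2x/\sqrt\eps}$ is Gaussian with variance of order $\eps^{-1/2}$. The quadratic growth bound is used only to solve \eqref{e:main} globally for fixed $\eps$. For comparison, the Dirichlet result \cite[Thm~1.5]{GH} is local in time, assumes $F(q)=q^2$ and a symmetric mollifier, and does not identify the limit as a Hopf--Cole solution. We do not treat non-Gaussian noise or unbounded domains.
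\end{remark}

\begin{remark}
It is asked in \cite[Rem.~1.11]{GH} whether the solution of \cite{GPS}, which has $b_\pm=\pm1$, arises from $F(q)=q^2$ and $\hat b_\pm=0$ for some mollifier. It does if $\rho$ may change sign. Take $\rho_0\ge0$, even in $x$ and so concentrated near $x=0$ that $0<a(\rho_0)\le\frac12$. For $\rho=(1+2h)\rho_0-h\rho_0(\cdot,\cdot+n)-h\rho_0(\cdot,\cdot-n)$ we have $c=0$, and $a$ is a quadratic polynomial in $h$ whose leading coefficient tends to $6a(\rho_0)$ as $n\to\infty$. So $a=1$ for suitable $n$ and $h$.
\end{remark}

The proof compares \eqref{e:main} with a reference equation to which It\^o's formula applies. In the spirit of the perturbed test function method \cite{Evans}, we correct the reference solution into an approximate solution of \eqref{e:main}, and conclude by the maximum principle. Since stability comes from that principle, our stochastic estimates may lose small powers of $\eps$. They use conditional expectations on dyadic scales, as in stochastic sewing \cite{Le}, and Malliavin derivatives, as in \cite{LOTT,KWX}. The expansion around the linear solution follows \cite{HQ,HX}, and the appearance of a drift goes back to \cite{HS}.

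Section~\ref{s:linear} collects the tools and introduces the reference equation. In Section~\ref{s:fields} we define the basic random fields and analyse the boundary layer. Section~\ref{s:local} develops a calculus for the terms generated near the microscopic scale, which Section~\ref{s:eff} uses to replace $F$ by a quadratic nonlinearity. Theorem~\ref{thm:main} is proved in Section~\ref{s:solve}, and Section~\ref{s:const} evaluates two integrals.

\section{Elements of the linear theory}\label{s:linear}

\subsection{Main definitions}

We write $z=(t,x)$, $z'=(t',x')$, $\|z\|=|t|^{1/2}+|x|$ and $\cL=\partial_t-\frac12\dx^2$. The letters $C$ and $\theta$ denote large and small positive constants that may change from line to line. For a random variable $Y$, real or $L^2(\R)$-valued, and a number $\Lambda$, we write $Y\lesssim\Lambda$ if $(\E|Y|^p)^{1/p}\le C_p\Lambda$ for all $p<\infty$. We write $Y\prec\Lambda$ if $Y\lesssim\eps^{-\kappa}\Lambda$ for all $\kappa>0$. Both relations are uniform in all points and scales involved. They are stable under products, conditional expectations and integration.

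Choose $t_0$ such that $\rho$ is supported in $\{|t|\le t_0\}$. Let $\cF_t$ be generated by $\xi$ up to time $t+t_0\eps^2$, so that $\xi_\eps$ is adapted, and put $\E_s=\E(\cdot\,|\cF_s)$. For an adapted field $f$ we denote by $\dot f(z,s)\in L^2(\R)$ the integrand at time $s$ in the It\^o representation of $f(z)$. By the Clark--Ocone formula it is $\E_s$ of the Malliavin derivative at time $s$, when that exists. For $s\le t$ we set
\[
d(x)=\eps\vee(1-|x|),\qquad \varrho=(t-s+\eps^2)^{1/2},\qquad
\omega=\omega_s(z)=\frac{\eps}{\eps\vee(d(x)\wedge\sqrt{t-s})} .
\]

Let $\Gamma_t$ be the heat kernel of $\frac12\dx^2$ on $D$ with homogeneous conditions of the given types. Let $\Gamma^*_t$ be the kernel with the types exchanged, and $\Gamma_\infty^*\in\{0,\frac12\}$ its limit as $t\to\infty$. Then $\dx\Gamma_tf=\Gamma_t^*\dx f$ if $f$ vanishes at the Dirichlet endpoints. Equations are understood in mild form with the kernel $\Gamma$. Neumann data $b_\pm$ then correspond to the source $\beta_b=\frac12(b_+\delta_1-b_-\delta_{-1})$, and a Dirac mass at a Dirichlet endpoint has no effect.

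Put $K(z,z')=\dx\Gamma_{t-t'}(x,x')\mathbf 1_{x'\in D}$. Let $K^{\le r}$ and $K^{>r}$ be its restrictions to $t-t'\le r^2$ and $t-t'>r^2$. The same letters denote the integral operators on $\R\times D$. With $r^2=t-t'$, the method of images and the eigenfunction expansion give
\begin{equation}\label{e:K}
|K(z,z')|\lesssim r^{-2}e^{-4|x-x'|/r-\theta r^2},\qquad
\int\frac{|K(z,z')|}{d(x')^{\alpha}}\,dx'\lesssim\frac{e^{-\theta r^2}}{r\,(r\vee d(x))^{\alpha}}
\end{equation}
for $0\le\alpha<1$. The second bound holds with $\prec$ for $\alpha=1$. Each space derivative costs a factor $r^{-1}$ and each time derivative a factor $r^{-2}$. The difference $J_z(z')=K(z,z')-G'_{t-t'}(x-x')$ satisfies
\begin{equation}\label{e:J}
|J_z(z')|\lesssim(1-|x|+\|z-z'\|)^{-2},
\end{equation}
with the corresponding bounds on derivatives away from the lines $x'=\pm1$.

\subsection{Preliminaries}

Fix $T$. For a function $f$ on $[0,T]\times D$, extended by zero, and for $\mu\ge1$, let
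\[
\|f\|_{-\alpha,\mu}=\sup_{r\le\mu^{-1/2}}\sup_{z,\varphi}r^\alpha|\scal{f,\varphi_z^r}|,\qquad
\vn f_\mu=\mu^{1/4}\|f\|_\infty+[f]_{1/2}.
\]
Here $\varphi_z^r$ is the $L^1$-preserving parabolic rescaling, centred at $z$, of a function supported in the unit ball with $C^2$ norm at most one. The seminorm $[\cdot]_{1/2}$ is the parabolic H\"older seminorm on $[0,T]\times D$. We omit $\mu$ if $\mu=1$.

\begin{lemma}\label{l:det}
The following deterministic bounds hold.

(i) If $0<\alpha<\frac12$, then $\|fh\|_{-1/2,\mu}\lesssim\mu^{-1/4}\|f\|_{-\alpha}\vn h_\mu$.

(ii) Let $(\cL+\mu)\phi=f$ with zero initial and boundary data. For $\alpha\in[\frac12,\frac34]$ and $0<\ell\le\mu^{-1/2}$,
\[
\mu^{1/2}\vn\phi_\mu+\vn{\dx\Gamma_{\ell^2}\phi}_\mu\lesssim\ell^{1/2-\alpha}\|f\|_{-\alpha,\mu}.
\]
For $\alpha=\frac12$ the operator $\Gamma_{\ell^2}$ may be omitted.
\end{lemma}

\begin{proof}
Part (i) follows from the bound $|\scal{f(h-h(z)),\varphi_z^r}|\lesssim r^{1/2-\alpha}\|f\|_{-\alpha}[h]_{1/2}$ for Young products \cite[Thm~3.10, Prop.~4.14]{Hai}. For (ii), extend by reflection and rescale to $\mu=1$. Schauder's estimate bounds $\phi$ in the parabolic space $C^{2-\alpha}$. The increments of $\dx\Gamma_{\ell^2}\phi$ at distance $r$ are therefore bounded by a multiple of $(r^{1-\alpha}\wedge r\ell^{-\alpha})\|f\|_{-\alpha}$, and $r^{1-\alpha}\wedge r\ell^{-\alpha}\le r^{1/2}\ell^{1/2-\alpha}$.
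\end{proof}

\begin{lemma}\label{l:avg}
Let $0<\alpha<1$. If $f$ is adapted and $\E_sf(z)\prec\Lambda\omega_s(z)^\alpha+\Lambda'$ for all $s\le t$, then $\|f\|_{-\alpha}\prec\Lambda\eps^\alpha+\Lambda'$.
\end{lemma}

\begin{proof}
We claim that $\scal{f,\varphi_z^r}\prec\Lambda(\eps/r)^\alpha+\Lambda'$. For $r\le\eps$ take $s=t$. Otherwise let $r_j=2^j\eps$, choose $n$ with $r_n\le r<r_{n+1}$, and write
\[
f=(f-\E_{t-r_0^2}f)+\sum_{j=1}^n(\E_{t-r_{j-1}^2}f-\E_{t-r_j^2}f)+\E_{t-r_n^2}f .
\]
Fix $x$ and integrate the $j$-th term, $0\le j\le n$, against the test function over consecutive time intervals of length $r_j^2$. The even intervals give martingale differences, and so do the odd ones. Burkholder's inequality thus gains a factor $r_j/r$ over the pointwise bound $\Lambda(\eps/r_j)^\alpha+\Lambda(\eps/d(x))^\alpha+\Lambda'$. The last term needs no gain. Integrating in $x$ and summing over $j$ proves the claim. Now apply it with $\alpha-\kappa$ in place of $\alpha$, and use Kolmogorov's criterion for distributions, as in \cite[Thm~10.7]{Hai}.
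\end{proof}

\subsection{Comparison and the reference equation}

The difference of two solutions of \eqref{e:main} with bounded slopes solves a linear equation with bounded drift and homogeneous boundary conditions. If the second solution has an extra source $f$, the maximum principle gives
\begin{equation}\label{e:comp}
\|u_1-u_2\|_\infty\le\|u_1(0)-u_2(0)\|_\infty+T\|f\|_\infty .
\end{equation}
For smooth initial data the slope stays bounded on bounded time intervals. Indeed, it obeys the maximum principle with source $\dx\xi_\eps$, and at a Dirichlet endpoint it is controlled by the classical barrier for quadratically growing nonlinearities \cite[Ch.~VI]{LSU}. By \eqref{e:comp} the solution map extends uniquely to continuous initial data, and this defines $u^\eps$.

The same facts hold for the reference equation
\begin{equation}\label{e:ref}
\cL\tilde u^\eps=\lambda(\dx\tilde u^\eps)^2-\lambda\Gamma_{2\eps^2}(x,x)+\nu\dx\tilde u^\eps+\beta_b+\tilde\xi_\eps,\qquad\tilde u^\eps(0)=u_0,
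\end{equation}
where $\tilde\xi_\eps=\Gamma_{\eps^2}\xi$ is smooth in space and white in time. Mollifications adapted to the boundary in this way are also used in \cite{DGR}.

\begin{lemma}\label{l:ref}
The Hopf--Cole solution $u$ exists for all times, and $\tilde u^\eps\to u$ in probability, uniformly on $[0,T]\times D$.
\end{lemma}

\begin{proof}
By It\^o's formula, $Z^\eps=\mathsf e(\tilde u^\eps)$ solves
\[
Z^\eps_t=\Gamma_t\mathsf e(u_0)+\int_0^t\Gamma_{t-s}\big(\nu\dx Z^\eps_s+(1+2\lambda Z^\eps_s)\beta_b\big)ds+\int_0^t\Gamma_{t-s}\big((1+2\lambda Z^\eps_s)\tilde\xi_\eps(ds)\big).
\]
The first integrand is an affine map of $Z^\eps_s\in C(D)$ with norm $O((t-s)^{-1/2})$. The classical theory \cite{Walsh,BC} therefore applies: the equation with $\xi$ in place of $\tilde\xi_\eps$ has a unique continuous adapted solution $Z$, and $Z^\eps\to Z$ uniformly in probability.

It remains to see that $W=1+2\lambda Z$ stays positive, for which we follow \cite{Mue}. The equation for $W$ is linear, and it inherits the comparison principle from its approximations. For large $n$, let $T_n$ be the first time at which $\min W=2^{-n}$. After $T_n$, the function $2^nW$ dominates the solution restarted from the constant $1$. By the strong Markov property the differences $T_{n+1}-T_n$ dominate positive i.i.d.\ variables, so $T_n\to\infty$.
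\end{proof}

\section{Definition of the basic fields and first properties}\label{s:fields}

\subsection{The Gaussian slope}

Let $\psi=K\xi_\eps$, $\tilde\psi=K\tilde\xi_\eps$ and $X=\sqrt\eps\psi$. These Gaussian fields are stationary in time, and the suprema of $X$ and $\sqrt\eps\tilde\psi$ over bounded time intervals are $\prec1$. For $|x|<1$ the variable $X(z)$ is non-degenerate, since convolution with $\rho_\eps$ is injective. Hence $F'(X(z))$ is well defined.

The integrands $k$ and $\tilde k$ of $\psi$ and $\tilde\psi$ are deterministic. By \eqref{e:K},
\begin{equation}\label{e:k}
\|e^{|x-\cdot|/\varrho}k(z,s)\|_2\lesssim\varrho^{-3/2},\qquad
\|e^{|x-\cdot|/\varrho}(k-\tilde k)(z,s)\|_2\lesssim\eps^{1/2}\varrho^{-2}.
\end{equation}
In the second bound the main contribution comes from mollifying the jump of $K$ at $x'=\pm1$. If $0\le t-t'\le(t-s)/2$ and $t-s\ge C\eps^2$, then also
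\begin{equation}\label{e:kinc}
\|k(z,s)-k(z',s)\|_2+\|\tilde k(z,s)-\tilde k(z',s)\|_2\lesssim\|z-z'\|\varrho^{-5/2}.
\end{equation}

The whole-line field $X^\infty=\sqrt\eps\,G'*\xi_\eps$ has covariance $Q(t/\eps^2,x/\eps)$. The function $Q$ is smooth and has a non-zero spectral density. Its Hessian at the origin is thus negative definite, and
\begin{equation}\label{e:Q}
|Q(z)|\lesssim(1+\|z\|)^{-1},\qquad\sigma^2-|Q(t,x)|\gtrsim1\wedge(t^2+x^2).
\end{equation}
From \eqref{e:J} and \eqref{e:k} we get $X-X^\infty\lesssim(\eps/d)^{1/2}$ and
\begin{equation}\label{e:cov}
\begin{gathered}
|\E X(z)X(z')|\lesssim\frac{\eps}{\eps+|t-t'|^{1/2}},\\
|\E X(z)X(z')-\E X^\infty(z)X^\infty(z')|\lesssim\frac\eps{d(x)}+\frac\eps{d(x')}.
\end{gathered}
\end{equation}
On the diagonal the last bound improves, by a cancellation already observed in \cite{GH}.

\begin{lemma}\label{l:var}
One has $\Var X(z)=\sigma^2-\eps\Gamma^*_\infty+O(\eps^2/d(x)^2)$ and $\sigma_\pm^2(x)=\sigma^2+O((1+x)^{-2})$. If $\pm1$ is a Neumann endpoint and $\pm x\ge0$, then $\Var X(z)=\sigma_\pm^2((1-|x|)/\eps)+O(\eps)$.
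\end{lemma}

\begin{proof}
For the first claim we may assume $d=d(x)\ge C\eps$. With $R_\eps=\rho_\eps*\bar\rho_\eps$,
\[
\Var\psi(z)-\sigma^2/\eps=\scal{2G'(z-\cdot)+J_z,R_\eps*J_z}.
\]
We replace $R_\eps*J_z$ by $J_z$. At distance more than $C\eps$ from the lines $x'=\pm1$ the error is $\lesssim\eps\int\|z'\|^{-2}(d+\|z'\|)^{-3}dz'\lesssim\eps/d^2$. Near these lines it is $\lesssim\eps\int_0^\infty(d^2+s)^{-2}ds=\eps/d^2$. By the eigenfunction expansion, what remains is
\[
\int_0^\infty\big(\|\dx\Gamma_s(x,\cdot)\|_{L^2(D)}^2-\|G_s'\|_2^2\big)ds
=\lim_{s\to0}\big(\Gamma^*_{2s}(x,x)-\Gamma_\infty^*-G_{2s}(0)\big)=-\Gamma^*_\infty .
\]
The same computation on a half-line gives the second claim. For the third, the kernels of the interval and of the half-line differ by $O((1+\|z-z'\|)^{-2})$, which changes $\Var\psi$ by $O(1)$.
\end{proof}

\subsection{The boundary layer}

We introduce
\begin{align*}
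A&=\eps^{-1/2}F'(X),&V&=\eps^{-1}(F(X)-F_0)+\beta_{\hat b},&y&=KV,\\
\tilde A&=2\lambda\tilde\psi,&\tilde V&=\lambda(\tilde\psi^2-\Gamma_{2\eps^2}(x,x))+\beta_b,&\tilde y&=K\tilde V,
\end{align*}
and $\Delta=A-\tilde A$. At a Dirichlet endpoint we add to $V$ the Dirac mass which makes $\E V$ and $\E\tilde V$ give equal mass to the adjacent half of $D$. This does not affect $y$.

Given $\cF_s$, the variable $X(z)$ is Gaussian with mean $\E_sX\lesssim\omega^{1/2}$ and variance $\sigma^2+O(\omega)$. We fix a large constant $L$ such that this variance is at least $\sigma^2/2$ when $\omega\le1/L$.

\begin{lemma}\label{l:A}
One has $\E_s\tilde A\lesssim\varrho^{-1/2}$ and $\E_s\Delta\lesssim\eps^{-1/2}\omega$. If $\omega\le1/L$, then $\dot\Delta(z,s)\lesssim\varrho^{-3/2}\omega^{1/2}$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{e:k}, and the second is trivial if $\omega>1/L$. Otherwise $\E_sA=\eps^{-1/2}\partial_m\Phi$ and $\dot A=k\,\partial_m^2\Phi$, both evaluated at the conditional mean and variance of $X(z)$. The function $\Phi$ is smooth for positive variances, with derivatives of polynomial growth in $m$. Since $F_1=0$, Taylor's formula gives $\partial_m\Phi-2\lambda\E_sX\lesssim\omega$ and $\partial_m^2\Phi-2\lambda\lesssim\omega^{1/2}$. We conclude by \eqref{e:k}.
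\end{proof}

Call $\varphi$ an \emph{$r$-bump} if it is measurable, supported in a time interval of length $r^2$, and satisfies $|\varphi|+r|\dx\varphi|\le r^{-3}e^{-|x-x_0|/r}$ on $\R\times D$ for some $x_0$. The next lemma is the only place where \eqref{e:b} is used.

\begin{lemma}\label{l:V}
For $r\le1$ and every $r$-bump $\varphi$,
\[
\scal{V,\varphi}\lesssim r^{-1},\qquad\scal{\tilde V,\varphi}\lesssim r^{-1},\qquad\scal{V-\tilde V,\varphi}\lesssim\eps^{1/4}r^{-5/4}.
\]
\end{lemma}

\begin{proof}
We start with the means. Since $\partial_v\Phi(0,\sigma^2)=\lambda$, Lemma~\ref{l:var} shows that the density of $\E V+\lambda\Gamma_\infty^*$ is $O(\eps/d^2)$. On a half of $D$ adjacent to a Neumann endpoint, this density has integral $\alpha_\pm+O(\sqrt\eps)$. Indeed, the region $d\ge\sqrt\eps$ contributes $O(\sqrt\eps)$. In the remaining region we use the last claim of Lemma~\ref{l:var}, noting that $\Phi(0,\cdot)$ is Lipschitz near $\sigma^2$ and locally $\frac12$-H\"older on $[0,\infty)$.

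The eigenfunction expansion gives $\Var\tilde\psi=\Gamma^*_{2\eps^2}(x,x)-\Gamma_\infty^*$. So the density of $\E\tilde V+\lambda\Gamma_\infty^*$ is $\lambda(\Gamma^*_{2\eps^2}-\Gamma_{2\eps^2})(x,x)=O(\eps/d^2)$. Next to a Neumann endpoint it equals $-2\lambda G_{2\eps^2}(2(1-|x|))$ up to an exponentially small error, and this function has integral $-\lambda/2$. Now \eqref{e:b} says precisely that
\[
\alpha_\pm\pm\tfrac12\hat b_\pm=-\tfrac12\lambda\pm\tfrac12b_\pm .
\]
Hence $\E(V-\tilde V)$ has mass $O(\sqrt\eps)$ on each half of $D$, and the integral of $(1-|x|)^{1/4}$ against its variation is $O(\eps^{1/4})$. This proves the three bounds for the means.

For the fluctuations, the Clark--Ocone formula gives $\dot V=k\,\E_sA$ and $\dot{\tilde V}=\tilde k\,\E_s\tilde A$. By \eqref{e:k} and Cauchy--Schwarz, the operators $f\mapsto\int f(x)k(z,s)dx$ and $f\mapsto\int f(x)(k-\tilde k)(z,s)dx$ have norms $O(\varrho^{-1})$ and $O(\eps^{1/2}\varrho^{-3/2})$ on $L^2$. It follows that, if $r>0$ and $|f(x)|\le r^{-1}e^{-|x-x_0|/r}$, then
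\begin{equation}\label{e:Vdot}
\int f\dot{\tilde V}(z,s)\,dx\lesssim r^{-1/2}\varrho^{-3/2},\qquad
\int f(\dot V-\dot{\tilde V})(z,s)\,dx\lesssim\Big(\frac\eps{r\wedge\varrho}\Big)^{1/4}r^{-1/2}\varrho^{-3/2}.
\end{equation}
For the second bound, write $\dot V-\dot{\tilde V}=(k-\tilde k)\E_s\tilde A+k\E_s\Delta$. The operator bounds give $\eps^{1/2}r^{-1/2}\varrho^{-2}$ for the first term, and also for the second term on $\{d\ge\varrho\}$. On $\{d<\varrho\}$ the triangle inequality gives $\varrho^{-3/2}\int|f|\eps^{1/2}d^{-1}\lesssim\varrho^{-3/2}\eps^{1/4}r^{-3/4}$. It remains to average \eqref{e:Vdot} over $t$ in an interval of length $r^2$ and to apply the Burkholder--Davis--Gundy inequality in $s$. This gives the second and third bounds. The first follows from them if $r\ge\eps$, and from $F(X)\lesssim1$ if $r<\eps$.
\end{proof}

The part of $K(z,\cdot)$ with $t-t'$ of order $r^2\le1$ is $O(r)$ times a sum of boundedly many $r$-bumps, and the part with $t-t'\ge1$ decays exponentially. Summing over dyadic scales, we get for $\eps\le r\le1$
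\begin{equation}\label{e:y}
K^{>r}V\prec1,\qquad K^{>r}(V-\tilde V)\lesssim(\eps/r)^{1/4},\qquad K^{>r}V(z)-K^{>r}V(z')\prec\|z-z'\|/r,
\end{equation}
and likewise for $\tilde V$. In the last bound we may assume $\|z-z'\|\le r/2$. The cut-off then produces a time slab of width $h^2=|t-t'|$, which we split into $h$-bumps of total weight $O(h^2/r)$.

The field $K^{\le\eps}V$ is bounded by a power of the local supremum of $1+|X|$, because $\int_0^1|\dx\Gamma_s(x,\pm1)|ds\lesssim1$. A similar bound holds for $\tilde V$. With Kolmogorov's criterion, we see that the suprema of $y$ and $\tilde y$ over bounded time intervals are $\prec1$.

Finally, let $U$ and $\tilde U$ be the solutions on $[-1,T]\times D$ of
\[
\cL U=\xi_\eps+V,\qquad\cL\tilde U=\tilde\xi_\eps+\tilde V
\]
with slopes $\psi+y$ and $\tilde\psi+\tilde y$. If both endpoints are of Neumann type, we normalise them to have spatial mean zero at time $-1$. Decomposing $\Gamma$ into bumps, and using the usual bounds for the Gaussian parts, we find that the increments of both fields are $\lesssim\|z-z'\|^{1/4}$ and that $U-\tilde U\lesssim\eps^{1/4}$. Thus
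\begin{equation}\label{e:U}
\tilde U\text{ is tight in }C([-1,T]\times D),\qquad\|U-\tilde U\|_\infty\to0\text{ in probability.}
\end{equation}

\section{Calculus of local fields}\label{s:local}

In this section $N$ is a parameter larger than a fixed constant, with $\eps N^4\le1$. We put $\ell=\eps N$ and let $1\le M\le N$. All bounds are uniform in $N$ and $M$. We fix a random field $P$ on $\R\times D$ such that
\begin{equation}\label{e:P}
P(t,\cdot)\text{ is $\cF_{t-\ell^2}$-measurable},\qquad\|P\|_\infty+[P]_{1/2}\le CM\text{ on $\R\times D$, almost surely}.
\end{equation}
It will stand for the slowly varying part of the slope. Set $v=y+P$ and $\tilde v=\tilde y+P$. We write $f\approx f'$ if there are $C$ and $\theta$ such that
\[
\E_s(f-f')(z)\prec M^2N^{-\theta}\qquad\text{whenever }\omega_s(z)\le N^{-C}.
\]
When proving such a relation we may thus assume that $\eps\le N^{-C}$ and $d(x)\ge\eps N^C$, for any fixed $C$.

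\subsection{Multiplication}

\begin{definition}
An adapted field $f$ is \emph{local} if there are a constant $C$ and a space-time stationary field $f^\infty$ on $\R^2$ such that, for $s<t$,
\[
f^\infty\prec N^C,\qquad f-f^\infty\prec N^C(\eps/d)^{1/2},\qquad f^\infty(z)-\E^sf^\infty(z)\prec N^C(\eps/\varrho)^{1/2}.
\]
Here $\E^s$ is the conditional expectation given the part of the noise that is independent of $\cF_s$. We write $\scal f=\E f^\infty$.
\end{definition}

In all our examples $f^\infty$ is obtained by using the kernels of the whole line. A local field satisfies $\E_sf-\scal f\prec N^C\omega^{1/2}$, so $f\approx\scal f$. The fields $X$ and $\sqrt\eps\tilde\psi$ are local. Locality is preserved by sums and products, and by composition with functions whose derivative is bounded by $N^C$ times a fixed polynomial. By \eqref{e:K} and \eqref{e:J} it is also preserved by $\eps^{-1}K^{\le\eps N^n}$, for fixed $n$. In particular
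\[
y_n=K^{\le\eps N^n}V,\qquad\tilde y_n=K^{\le\eps N^n}\tilde V
\]
are local, the contribution of the Dirac masses being $O(N^{2n}\eps^2/d^2)$. Since $G'_s$ has integral zero, $\scal{y_n}=\scal{\tilde y_n}=0$. Below, ``const'' denotes a number $\prec N^C$ built from whole-line expectations. It does not depend on $P$ or on the boundary conditions.

\begin{lemma}\label{l:mult}
If $f$ is local and $n$ is large enough, then
\[
fv\approx\scal fv+\scal{fy_n},\qquad fv^2\approx\scal fv^2+2\scal{fy_n}v+\mathrm{const}.
\]
The same holds with $\tilde v$ and $\tilde y_n$. Moreover $v\approx\tilde v$ and $v^2\approx\tilde v^2+\mathrm{const}$.
\end{lemma}

\begin{proof}
Let $f^\circ=f-\scal f$ and $s=t-\eps^2N^{2n}$. For large $n$ we have $\E_sf^\circ\prec N^{-1}$ when $d\ge\eps N^n$. The variable $v-y_n$ is $\prec M$, and it differs by $O(M\sqrt\eps N^{n/2})$ from an $\cF_s$-measurable one. Hence $f^\circ(v-y_n)\approx0$ and $f^\circ(v-y_n)^2\approx0$. The first relation gives the first claim, since $f^\circ y_n$ is local. The second gives $f^\circ v^2\approx2(f^\circ y_n)v-f^\circ y_n^2$, to which we apply the first claim. For the last two statements, \eqref{e:y} allows us to replace $v-\tilde v$ by the centred local field $y_1-\tilde y_1$. We then multiply by $v+\tilde v$ and use the first claim again.
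\end{proof}

\subsection{Composition with measurable functions}

As $F'$ has no modulus of continuity, $F'(X)$ need not be local. We now show that inside conditional expectations it may be replaced by a smooth function.

Fix $z$ with $d(x)\ge\eps N^3$. Call $z'$ \emph{admissible} if
\[
N^{-1/5}\le(t-t')/\eps^2\le N^2-N^{9/10},\qquad|x-x'|\le\eps N^2 .
\]
The integral of $\eps^{-1}|K^{\le\ell}(z,\cdot)|$ over the other points is $O(N^{-1/10})$. For admissible $z'$, write the pair $W=(X(z),X(z'))$ as $\E_{t-\ell^2}W+\Sigma^{1/2}g$, with $g$ a standard Gaussian vector in $\R^2$. By \eqref{e:k} and \eqref{e:cov}, $\Sigma$ is within $O(N^{-9/20})$ of the whole-line covariance matrix. So $\Sigma\gtrsim N^{-2/5}$ by \eqref{e:Q}.

Let $\cG\supset\cF_{t-\ell^2}$ be generated by the part of the noise orthogonal to $g$. We call a random variable $Y$ \emph{regular} if, as a function of $g$, it is locally Lipschitz and $|Y|+|\partial_gY|\le\Lambda(1+|g|)^C$ for some $\cG$-measurable $\Lambda\prec N^4$.

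\begin{lemma}\label{l:shift}
Let $\varphi\colon\R^2\to\R$ be measurable and of polynomial growth. If $Y\in\R^2$ and $Y'\in\R$ are regular and $0\le h\le N^{-16}$, then
\[
\E\big((\varphi(W+hY)-\varphi(W))Y'\,\big|\,\cG\big)\prec N^{-1}.
\]
\end{lemma}

\begin{proof}
Consider deterministic functions of $g$ such that $|f|$, $|p|$ and $|\partial p|$ are at most $(1+|g|)^C$, and $|q|+|\partial q|\le\eta(1+|g|)^C$. We claim that
\[
|\E(f(g+q(g))-f(g))p(g)|\lesssim\eta^{1/2}+\eta^{C'} .
\]
This is clear unless $\eta$ is small. In that case the region $|g|>\eta^{-\theta}$ contributes $O(\eta)$. On the complementary ball, for small $\theta$, the map $g\mapsto g+q(g)$ is injective with Jacobian $1+O(\eta^{3/4})$. Changing variables moves the shift from $f$ to the product of $p$ and the Gaussian density, which is Lipschitz. This proves the claim. We apply it conditionally on $\cG$ with $q=h\Sigma^{-1/2}Y$, so that $\eta\prec hN^5$. The resulting bound is $\prec N^4(hN^5)^{1/2}\le N^{-1}$.
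\end{proof}

\subsection{The terms of order one}

For $d(x)\ge L\eps$, let $\check X(z)=X(z)-\E_{t-L^2\eps^2}X(z)$ and $\Xi(z)=\check X(z)/\Var\check X(z)$. Let $\nabla$ be the derivative in the Cameron--Martin direction associated with $\Xi(z)$, and put $\nabla^*Y=\Xi Y-\nabla Y$. Then $\nabla X(z)=1$, $\nabla P(z)=0$, and $\E_s(Y'\nabla Y)=\E_s(Y\nabla^*Y')$ for $s\le t-L^2\eps^2$. The numbers $\nabla X(z')=\E X(z')\Xi(z)$ are bounded, and
\begin{equation}\label{e:nablay}
\nabla y(z)=\eps^{-1}\int K^{\le L\eps}(z,z')\,\nabla X(z')\,F'(X(z'))\,dz'\lesssim1 .
\end{equation}
For $d(x)<L\eps$ we set $\Xi=0$ and $\nabla=0$.

Put $\cH(z,q)=\eps^{-1}(F(X(z)+\sqrt\eps q)-F(X(z)))$ and
\[
\fr=\int_0^1F'(X+\vartheta\sqrt\eps v)\big((1-\vartheta)v^2\Xi-v\nabla y\big)\,d\vartheta\prec M^2 .
\]
The following identity takes the place of a second order Taylor expansion.

\begin{lemma}\label{l:rem}
If $\omega_s(z)\le1/L$, then $\E_s(\cH(z,v)-Av-\fr)=0$.
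\end{lemma}

\begin{proof}
Suppose first that $F$ is smooth and put $X_\vartheta=X+\vartheta\sqrt\eps v$. Then $\cH(z,v)-Av=\int_0^1(1-\vartheta)v^2F''(X_\vartheta)d\vartheta$, and
\[
v^2F''(X_\vartheta)=v^2\nabla\big(F'(X_\vartheta)\big)-\vartheta v\nabla y\,\partial_\vartheta F'(X_\vartheta).
\]
Integrate by parts, in the noise for the first term and in $\vartheta$ for the second. The coefficient of $F'(X_\vartheta)$ becomes $(1-\vartheta)(v^2\Xi-2v\nabla y)+(1-2\vartheta)v\nabla y$, as claimed. The resulting identity involves only $F$ and $F'$, so it extends to Lipschitz $F$ by mollification at fixed $\eps$.
\end{proof}

Let $\tilde B=\tilde A\tilde y+\nu\tilde\psi$, and let $\bar C$ be any number of order at most $\eps^{-1/2}$. The response of the slope on scales below $\ell$ is described by
\begin{align*}
\chi(z)&=\int K^{\le\ell}(z,z')\big(\cH(z',y(z')+P(z))-\bar C\big)dz',&\fs&=\cH(z,v+\chi)-\cH(z,v),\\
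\tilde\chi(z)&=\int K^{\le\ell}(z,z')\big(\tilde B(z')+\tilde A(z')P(z)\big)dz',&\tilde\fs&=\tilde A\tilde\chi .
\end{align*}
Note that $\chi,\tilde\chi\prec\sqrt\eps NM$ and $\fs,\tilde\fs\prec NM$.

\begin{proposition}\label{p:local}
There are numbers $C^{(2)},C^{(3)}\prec N^C$, independent of $P$, $\bar C$ and the boundary conditions, such that
\begin{equation}\label{e:loc1}
\fr+\fs\approx\lambda\tilde v^2+\nu\tilde v+C^{(2)},\qquad\tilde\fs\approx C^{(3)}.
\end{equation}
Moreover, with $M=1$,
\begin{equation}\label{e:loc2}
F'(X)\nabla^*y+AK^{\le\ell}A\approx2\lambda\tilde y+\nu,\qquad\tilde AK^{\le\ell}\tilde A\approx0 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: smoothing.} For $d\ge\eps N^3$ the contribution of $\bar C$ to $\fs$ is exponentially small in $N$, because $G_s'$ has integral zero. Up to this error, and with $v'=y(z')+P(z)$,
\[
\fs=\eps^{-1}\int K^{\le\ell}(z,z')\,v'\int_{[0,1]^2}F'\big(X(z)+\sqrt\eps(v+\vartheta\chi)\big)F'\big(X(z')+\vartheta'\sqrt\eps v'\big)\,d\vartheta\,d\vartheta'\,dz' .
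\]
By \eqref{e:nablay}, the terms of $\fr$ and of the first expression in \eqref{e:loc2} have the same form, or contain only one factor $F'$. Non-admissible points $z'$ contribute $\prec M^2N^{-1/10}$.

For admissible $z'$, every value of $X$ is an affine function of $g$ with bounded slope, and is independent of $g$ before time $t-\ell^2$. As $\eps^{-1}\int|K^{\le\ell}|\lesssim N$, the variables $v$, $v'$, $y_n$ and $\chi$ are regular with $\Lambda\prec N$. Hence the products occurring above are regular too. Let $F_*'$ be the convolution of $F'$ with a Gaussian density of standard deviation $N^{-16}$. We apply Lemma~\ref{l:shift} twice: first to remove the shifts of size $\sqrt\eps$, then to insert independent Gaussian shifts of size $N^{-16}$. This replaces every factor $F'(X+\dots)$ by $F'_*(X)$.

Let $A_*$ and $(\nabla y)_*$ be defined like $A$ and \eqref{e:nablay}, with $F_*'$ in place of $F'$. In $v'=v+y(z')-y(z)$ we may replace the increment of $y$ by that of $y_3$, by \eqref{e:y}. We obtain
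\[
\fr+\fs\approx f_2v^2+f_1v+f_0,\qquad F'(X)\nabla^*y+AK^{\le\ell}A\approx2f_2y+f_1,
\]
with the local fields
\begin{gather*}
f_2=\tfrac12F_*'(X)\Xi,\qquad f_1=A_*K^{\le\ell}A_*-F_*'(X)(\nabla y)_*,\\
f_0=A_*K^{\le\ell}(A_*y_3)-y_3A_*K^{\le\ell}A_* .
\end{gather*}

\emph{Step 2: the coefficients.} Integration by parts gives $\scal{f_2}=\frac12\partial_m^2\Phi(0,\sigma^2+N^{-32})=\lambda+O(N^{-1})$. By Lemma~\ref{l:mult}, the first relations in \eqref{e:loc1} and \eqref{e:loc2} follow once we show that $\scal{f_1+2f_2y_n}-\nu\prec N^{-\theta}$.

Step 1 applies equally on the whole line. Used backwards, it replaces $\scal{f_1+2f_2y_n}$ by the whole-line expectation of $AK^{\le\ell}A+F'(X)\nabla^*y_n$. For smooth $F$ the second term has the same mean as $F''(X)y_n$. By Mehler's formula, and mollification of $F$, the expectation therefore equals
\[
\sum_{j\ge1}\frac1{j!}\int\big(F_{j+1}^2\mathbf 1_{s\le N^2}+F_jF_{j+2}\mathbf 1_{s\le N^{2n}}\big)G_s'(x)Q(s,x)^j\,ds\,dx .
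\]
Since $\sum_jF_{j+1}^2\sigma^{2j}/j!=\E F'(\sigma g)^2<\infty$, Cauchy--Schwarz shows that the sum of the integrands over $j\ge2$ is $O(|G'|Q^2)$. By \eqref{e:Q}, the cut-offs in these terms can be removed at a cost $O(N^{-1})$. As $F_1=0$, the term $j=1$ is $-2\lambda^2c+O(N^{-1})$, by the identity \eqref{e:drift} below. This gives \eqref{e:nu}.

\emph{Step 3: the reference terms.} The field $\tilde AK^{\le\ell}\tilde A$ is local. It is centred, because the whole-line covariance of $\tilde\psi$ is even in $x$. As in Step 1, but without smoothing, $\tilde\fs\approx(\tilde AK^{\le\ell}\tilde A)\tilde v+\tilde f_0$ with $\tilde f_0$ local. Lemma~\ref{l:mult} completes the proof.
\end{proof}

\section{The effective nonlinearity}\label{s:eff}

\subsection{The product $Ay$}

The field $B=Ay$ is of size $\eps^{-1/2}$, and it has to be controlled on all scales.

\begin{proposition}\label{p:B}
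There are $\theta\in(0,\frac14]$ and $C^{(1)}=O(\eps^{-1/2})$, independent of the boundary conditions, such that for all $s\le t$
\[
\E_s\tilde B\prec\eps^{-1/2}\omega^{1/2},\qquad\E_s(B-\tilde B-C^{(1)})\prec\eps^{-1/2}\omega^{1/2+\theta}.
\]
\end{proposition}

\begin{proof}
Since $B,\tilde B\prec\eps^{-1/2}$, we may assume that $\omega$ is smaller than a fixed constant. By Lemma~\ref{l:A}, $(\E A)y\prec\eps^{-1/2}\omega$. We may therefore replace $B$ by $B^\circ=A^\circ y$, where $A^\circ=A-\E A$.

\emph{Step 1: the means.} We have $\E\tilde B=0$, as $\tilde B$ is odd in the noise. Further,
\[
\E B^\circ(z)=\eps^{-3/2}\int K(z,z')S(z,z')\,dz',\qquad S(z,z')=\Cov\big(F'(X(z)),F(X(z'))\big).
\]
Let $S^\infty$ and $C^{(1)}$ be the whole-line versions of $S$ and $\E B^\circ$. Let $e_n(\varsigma)$ be the coefficients of $F(\varsigma\,\cdot)$ in the orthonormal Hermite basis. For bounded $\varsigma$, the sum $\sum ne_n(\varsigma)^2$ is bounded and $\varsigma\mapsto(e_n(\varsigma))_n$ is Lipschitz with values in the square-summable sequences. Also $e_1(\sigma)=0$. If $X(z)$ and $X(z')$ have standard deviations $\varsigma,\varsigma'$ and correlation $\gamma$, then
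\[
S=\varsigma^{-1}\sum_{n\ge1}\sqrt{n+1}\,e_{n+1}(\varsigma)e_n(\varsigma')\gamma^n .
\]
In particular $|S^\infty|\lesssim1\wedge\eps^2\|z-z'\|^{-2}$. So $C^{(1)}=O(\eps^{-1/2})$, and $\eps^{-3/2}\int|J_zS^\infty|\lesssim\eps^{1/2}/d(x)$. We claim that, with $r^2=t-t'$,
\begin{equation}\label{e:S}
|S-S^\infty|\lesssim\frac\eps{\eps+r}\Big(\frac\eps{d(x)}+\frac\eps{d(x')}\Big)^{3/4}\Big(1\vee\frac\eps{|x-x'|}\Big)^{1/2}.
\end{equation}
If $d(x')\le L\eps$, this follows from \eqref{e:cov}, since $\Var F(X(z'))\lesssim\varsigma'^2$ gives $|S|\lesssim|\gamma|\varsigma'$.

Otherwise $\varsigma$ and $\varsigma'$ are bounded below, and $|\gamma|+|\gamma^\infty|\lesssim\eps/(\eps+r)$. The triple $(\varsigma,\varsigma',\gamma)$ is within $O(\eps/d(x)+\eps/d(x'))$ of $(\sigma,\sigma,\gamma^\infty)$. The term $n=1$ is $O(|\gamma||\varsigma'-\sigma|)$. The sum over $n\ge2$ is Lipschitz in $(\varsigma,\varsigma')$ with constant $O(\gamma^2)$. Its derivative in $\gamma$ is $O(\sup_{n\ge2}\sqrt n|\gamma|^{n-1})=O(|\gamma|(1-|\gamma|)^{-1/2})$. Hence its increment between $\gamma$ and $\gamma^\infty$ is at most of order
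\[
(|\gamma|+|\gamma^\infty|)\,|\gamma-\gamma^\infty|^{3/4}(1-|\gamma^\infty|)^{-1/4},
\]
and \eqref{e:S} follows from \eqref{e:Q}. Integrating \eqref{e:S} with the help of \eqref{e:K}, we get $\E B^\circ-C^{(1)}\prec\eps^{-1/2}(\eps/d)^{3/4}$.

\emph{Step 2: the integrands.} The quantity $\omega_s(z)$ does not increase as $s$ decreases. By the Burkholder--Davis--Gundy inequality it thus remains to prove
\begin{equation}\label{e:Bdot}
\dot{\tilde B}(z,s)\prec\varrho^{-3/2},\qquad(\dot B^\circ-\dot{\tilde B})(z,s)\prec\varrho^{-3/2}\omega^\theta .
\end{equation}
The Clark--Ocone formula and integration by parts give, first for smooth $F$ and then by mollification,
\begin{align*}
\dot B^\circ(z,s)&=k(z,s)\E_s\big(F'(X)\nabla^*y\big)+\int_{t'>s}K(z,z')k(z',s)\E_s\big(A^\circ(z)A(z')\big)dz',\\
\dot{\tilde B}(z,s)&=\tilde k(z,s)\E_s(2\lambda\tilde y+\nu)+\int_{t'>s}K(z,z')\tilde k(z',s)\E_s\big(\tilde A(z)\tilde A(z')\big)dz' .
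\end{align*}
We choose $N=\omega^{-1/C}$, with $C\ge4$ so large that \eqref{e:loc2} applies, and split $K$ at $\ell=\eps N$.

In the part $K^{\le\ell}$ we replace $k(z',s)$ by $k(z,s)$, $\tilde k(z',s)$ by $\tilde k(z,s)$, and $A^\circ$ by $A$. By \eqref{e:kinc} this costs $\varrho^{-3/2}N^2\omega$. By \eqref{e:loc2} and \eqref{e:k}, in both lines the first term and the part $K^{\le\ell}$ then add up to $\tilde k\,\E_s(2\lambda\tilde y+\nu)$, up to an error $\prec\varrho^{-3/2}N^{-\theta}$.

In the part $K^{>\ell}$ we write the conditional expectation as a product of conditional means plus a conditional covariance $\Cov_s$. The products contribute $\E_sA^\circ\,K^{>\ell}\dot V$ and $\E_s\tilde A\,K^{>\ell}\dot{\tilde V}$. Integrating \eqref{e:Vdot} in $t'$ gives
\[
K^{>\ell}\dot{\tilde V}\lesssim\varrho^{-1},\qquad K^{>\ell}(\dot V-\dot{\tilde V})\lesssim\eps^{1/4}\varrho^{-5/4}.
\]
Lemma~\ref{l:A} gives $\E_s\tilde A\lesssim\varrho^{-1/2}$ and $\E_s(A^\circ-\tilde A)\lesssim\varrho^{-1/2}\omega^{1/2}$. So the products satisfy \eqref{e:Bdot}.

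For the covariances, let $r^2=t-t'\ge\ell^2$ and $r_j=2^j\eps$. Split $[s,t']$ at the times $t'-r_j^2$, and use the orthogonality of martingale increments. By Lemma~\ref{l:A}, the increments over the $j$-th interval of the martingales generated by $A(z)$ and $\tilde A(z)$ are $\lesssim r_j(r\vee r_j)^{-3/2}$. For $\Delta(z)$ there is an extra factor $N^{-1/2}$. The increments for $\tilde A(z')$ are $\lesssim r_j^{-1/2}$, and those for $\Delta(z')$ are $\lesssim\eps^{1/2}(r_j^{-1}+d(x')^{-1})$. Summing over $j$, we find
\begin{gather*}
\Cov_s(\tilde A(z),\tilde A(z'))\lesssim r^{-1},\qquad\Cov_s(\Delta(z),\tilde A(z'))\lesssim N^{-1/2}r^{-1},\\
\Cov_s(A(z),\Delta(z'))\lesssim(\eps/r)^{1/2}\big(r^{-1}\log(r/\eps)+d(x')^{-1}\big).
\end{gather*}
Put $\varrho'^2=t'-s+\eps^2$ and integrate in $x'$ using \eqref{e:K}. The covariance term of $\dot{\tilde B}$ is bounded by $\int_s^{t-\ell^2}e^{-\theta r^2}r^{-2}\varrho'^{-3/2}dt'\prec\varrho^{-3/2}$. For the difference of the two covariance terms, the integrand gains a factor $N^{-1/2}+(\eps/\varrho')^{1/2}$, the second summand coming from $k-\tilde k$. The integral is then $\prec\varrho^{-3/2}N^{-1/2}$. This proves \eqref{e:Bdot}.
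\end{proof}

\subsection{Replacement by a quadratic function}

We return to general $N$, $M$ and $P$ as in Section~\ref{s:local}. Call a field \emph{negligible} if it is a finite sum of fields $f$, each satisfying
\[
\ell^{1/2-\alpha}\|f\|_{-\alpha}\prec M^2N^{-\theta}\qquad\text{for some }\alpha\in[\tfrac12,\tfrac34].
\]
Set $\bar C=C^{(1)}+C^{(2)}-C^{(3)}$ and
\[
\cE[P]=\tilde B+\tilde AP+\lambda(\tilde y+P)^2+\nu(\tilde y+P).
\]

\begin{proposition}\label{p:eff}
If $\eps\le N^{-C}$ for a sufficiently large $C$, then the fields $\cH(\cdot,v+\chi)-\bar C-\cE[P]-C^{(3)}$ and $\tilde\fs-C^{(3)}$ are negligible.
\end{proposition}

\begin{proof}
The first field equals
\[
(B-\tilde B-C^{(1)})+(\cH(\cdot,v)-Av-\fr)+(\fr+\fs-\lambda\tilde v^2-\nu\tilde v-C^{(2)})+\Delta P .
\]
We apply Lemma~\ref{l:avg} to each term. For the first we use Proposition~\ref{p:B} and $\alpha=\frac12+\theta$. The second is $\prec M^2\eps^{-1/2}$, and by Lemma~\ref{l:rem} its conditional expectation vanishes for $\omega\le1/L$. So its norm with $\alpha=\frac34$ is $\prec M^2\eps^{1/4}$. The third term is $\prec N^C$, so by \eqref{e:loc1} its conditional expectation is $\prec N^C\omega^{1/2}+M^2N^{-\theta}$ for all $s\le t$. Here we take $\alpha=\frac12$. The field $\tilde\fs-C^{(3)}$ is treated in the same way.

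For the last term put $\bar\Delta=\mathbf 1_{d\ge\ell}\E_{t-\ell^2}\Delta$. By \eqref{e:P} and Lemma~\ref{l:A}, $\E_s((\Delta-\bar\Delta)P)\prec M\eps^{-1/2}\omega$. Indeed, for $s<t-\ell^2$ this expectation vanishes if $d\ge\ell$, while $\omega=\eps/d$ if $d<\ell$. So $\|(\Delta-\bar\Delta)P\|_{-3/4}\prec M\eps^{1/4}$. Finally $\E_s\bar\Delta\prec\eps^{-1/2}(\omega\wedge N^{-1})$, whence $\|\bar\Delta\|_{-1/2+\kappa}\prec\eps^{-\kappa}N^{-1/2}$ for every small $\kappa$. Lemma~\ref{l:det}(i) gives $\|\bar\Delta P\|_{-1/2}\prec MN^{-1/2}$.
\end{proof}

\section{Solving the equation}\label{s:solve}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\theta\le1$ be the exponent in Proposition~\ref{p:eff}. We take
\[
N=\eps^{-\theta_0},\qquad M=N^{\theta/10},\qquad\mu=M^8,\qquad C_\eps=\eps^{-1}F_0+\bar C .
\]
Here $\theta_0>0$ is so small that Proposition~\ref{p:eff} applies, that $\ell\le\mu^{-1/2}$, and that all the quantities $\sqrt\eps N^C$ below are at most $N^{-1}$.

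The bounds in this proof are pathwise, and hold on events whose probability tends to one. In particular we may assume that the suprema of $X$, $\sqrt\eps\tilde\psi$, $y$ and $\tilde y$ over $[-1,T]\times D$ are at most $M^{1/40}$. By Lemma~\ref{l:avg}, Lemma~\ref{l:A} and Proposition~\ref{p:B}, we may assume the same for $\|\tilde A\|_{-1/2+\kappa}$ and $\|\tilde B\|_{-1/2+\kappa}$, with $\kappa>0$ small.

\emph{Step 1: the initial condition.} Fix $\eta\in(0,1)$ and put $w_0=\Gamma_\eta(u_0-\tilde U(-\eta))$. By \eqref{e:U}, $\|w_0\|_{C^2}$ is tight. We redefine $w_0=0$ on the event where this norm exceeds $M^{1/2}$. Again by \eqref{e:U}, the error $e_\eta=\|\tilde U(0)+w_0-u_0\|_\infty$ tends to zero in probability as $\eps\to0$ and then $\eta\to0$. Let $\tilde w$ solve
\[
\cL\tilde w=\cE[\dx\tilde w],\qquad\tilde w(0)=w_0,
\]
with homogeneous boundary conditions. Then $\tilde U+\tilde w$ solves the equation in \eqref{e:ref}, so
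\begin{equation}\label{e:refclose}
\|\tilde U+\tilde w-\tilde u^\eps\|_\infty\le e_\eta .
\end{equation}
By Lemma~\ref{l:ref}, $\|\tilde w\|_\infty$ is tight.

\emph{Step 2: the slope of the reference solution.} The function $\zeta=\mathsf e(\tilde w)$ solves the linear equation
\[
\cL\zeta=(1+2\lambda\zeta)\cE[0]+(\tilde A+2\lambda\tilde y+\nu)\dx\zeta .
\]
Both coefficients have $\|\cdot\|_{-1/2+\kappa}$ norm $O(M_0)$, where $M_0=M^{1/20}$. Add $\mu_0(\zeta-\zeta(0))$ to both sides and apply Lemma~\ref{l:det} to $\zeta-\zeta(0)$. The finite quantity $\Theta_0=\mu_0^{1/2}\vn\zeta_{\mu_0}+\vn{\dx\zeta}_{\mu_0}$ satisfies
\[
\Theta_0\lesssim\mu_0^{3/4}(\|\zeta\|_\infty+\|\zeta(0)\|_{C^2})+M_0(1+\mu_0^{-1/4}\Theta_0).
\]
Taking for $\mu_0$ a large multiple of $M_0^4$, we see that $M_0^{-3}\Theta_0$ is tight. Since $\dx\tilde w=\dx\zeta/(1+2\lambda\zeta)$, the variable $M_0^{-6}\vn{\dx\tilde w}$ is tight too. We may therefore assume that
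\begin{equation}\label{e:apriori}
\|\tilde w\|_\infty+\vn{\dx\tilde w}+\vn{\dx\Gamma_{\ell^2}\tilde w}\le M^{1/2}.
\end{equation}

\emph{Step 3: an approximate solution.} Let $w$ solve the damped equation
\begin{equation}\label{e:w}
\cL w=\cH(z,y+\dx w)-\bar C-\mu(w-\tilde w),\qquad w(0)=w_0,
\end{equation}
with homogeneous boundary conditions. By Picard iteration it is adapted, and it exists as long as $w$ and $\dx w$ stay bounded. Let $\tau\le T$ be the first time $t$ at which
\begin{equation}\label{e:stop}
\|f\|_\infty+\|\dx f\|_\infty+[\dx\Gamma_{\ell^2}f]_{1/2},
\end{equation}
computed on $[0,t]\times D$, reaches $M$ for $f=w$ or $f=\tilde w$. If there is no such time, put $\tau=T$. These quantities are continuous in $t$. Set
\[
P(t)=\dx\Gamma_{\ell^2}w\big((t-\ell^2)^+\wedge\tau\big)\quad(t\ge0),\qquad P(t)=(1+2t/\eta)^+P(0)\quad(t<0),
\]
and define $\tilde P$ from $\tilde w$ in the same way. As $w_0$ is $\cF_{-\eta}$-measurable, both fields satisfy \eqref{e:P} for small $\eps$, with a constant depending on $\eta$. We build $v$ and $\chi$ from $P$, and $\tilde\chi$ and $\tilde\fs$ from $\tilde P$.

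On $[\ell^2,\tau]$, Duhamel's formula reads $\dx w=P+K^{\le\ell}\cL w$. In the relevant range, $\cH$ and its Lipschitz constant in the slope are $O(\eps^{-1/2}N^C)$. Hence $\dx w-P=O(\sqrt\eps N^C)$, and by the bound on $w_0$ this also holds for $t\le\ell^2\wedge\tau$. It follows that
\[
\dx w(z')-P(z)=O\big(\sqrt\eps N^C+M\|z-z'\|^{1/2}\big).
\]
Inserting this into Duhamel's formula gives $\dx w=P+\chi+O(\eps N^C)$ on $[\ell^2,\tau]$. In the same way $\dx\tilde w=\tilde P+\tilde\chi+O(\eps N^C)$ there. So on $[0,\tau]$ we have
\[
\cH(z,y+\dx w)=\cH(z,v+\chi),\qquad\cE[\dx\tilde w]=\cE[\tilde P]+\tilde\fs,
\]
up to errors $O(\sqrt\eps N^C+N^C\mathbf 1_{t\le\ell^2})$. These errors have $\|\cdot\|_{-1/2}$ norm $O(\sqrt\eps N^C)$.

\emph{Step 4: closing the estimate.} By Proposition~\ref{p:eff}, the difference $\phi=w-\tilde w$ solves on $[0,\tau]$
\[
(\cL+\mu)\phi=\big(\tilde A+\lambda(2\tilde y+P+\tilde P)+\nu\big)(P-\tilde P)+f,\qquad\phi(0)=0 .
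\]
Here $f$ is a finite sum of terms, each with $\ell^{1/2-\alpha}\|\cdot\|_{-\alpha}\le M^3N^{-\theta}$ for some $\alpha\in[\frac12,\frac34]$. Let $\Theta=\mu^{1/2}\vn\phi_\mu+\vn{\dx\Gamma_{\ell^2}\phi}_\mu$, computed on $[0,\tau]\times D$. Then $\vn{P-\tilde P}_\mu\le\Theta$, and the factor multiplying $P-\tilde P$ has $\|\cdot\|_{-1/2+\kappa}$ norm $O(M)$. Lemma~\ref{l:det} yields
\[
\Theta\lesssim M\mu^{-1/4}\Theta+M^3N^{-\theta}.
\]
Since $M\mu^{-1/4}=M^{-1}\to0$, we get $\Theta\lesssim M^3N^{-\theta}=M^{-7}$. Moreover $\|\dx\phi\|_\infty\le\Theta+O(\sqrt\eps N^C)$. With \eqref{e:apriori}, this shows that \eqref{e:stop} is $O(M^{1/2})$ at time $\tau$ for both functions. Therefore $\tau=T$, and
\[
\mu\|\phi\|_\infty\le\mu^{1/4}\Theta\lesssim M^{-5}.
\]

By \eqref{e:w}, the function $U+w$ solves the equation in \eqref{e:main}, with the correct boundary conditions and the extra source $-\mu\phi$. From \eqref{e:comp} and \eqref{e:refclose} we conclude that
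\[
\|u^\eps-\tilde u^\eps\|_\infty\le2e_\eta+2\|U-\tilde U\|_\infty+(1+T\mu)\|\phi\|_\infty .
\]
Let $\eps\to0$ and then $\eta\to0$. The convergence follows from \eqref{e:U} and Lemma~\ref{l:ref}. If $\rho$ is even in $x$, then so are $R$ and $Q$, and $\sigma_+=\sigma_-$. This gives the last assertion.
\end{proof}

\section{Expressions for the constants}\label{s:const}

\subsection{The boundary term}

We prove \eqref{e:mass}. Take two Neumann endpoints, and write $I_\pm$ for the integral in \eqref{e:mass}. By Lemma~\ref{l:var}, $\Var\psi-\sigma^2/\eps$ converges weakly to $I_+\delta_1+I_-\delta_{-1}$. We compute this limit in a second way.

Let $\Gamma^\circ=\Gamma-\frac12$, and let $\Psi$ be the space-time convolution of $\Gamma^\circ$ with $\xi_\eps$. For $f=\Gamma_s^\circ(x,y)$ and $h=\Gamma^\circ_{s'}(x,y')$ one has $\dx f\,\dx h=(\frac12\dx^2-\partial_s-\partial_{s'})(fh)$. Integrating against $R_\eps(s'-s,y-y')$ gives
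\[
\Var\psi=\tfrac12\dx^2\Var\Psi+2\int_0^\infty\!\!\int_D\Gamma_s(x,y')R_\eps(s,x-y')\,dy'\,ds+O(1).
\]
The bounded term creates no mass at the boundary. The variance of $\Psi$ has vanishing derivative at $\pm1$, and it converges to $\int_0^\infty\Gamma^\circ_{2s}(x,x)ds=\frac12x^2+\frac16$. Tested against $\varphi$ with $\varphi'(\pm1)=0$, the first term therefore converges to $\frac12\int\varphi-\frac12(\varphi(1)+\varphi(-1))$.

The second term is $\sigma^2/\eps$ plus two boundary layers. By the method of images, the left layer has limiting mass
\[
2\int R(s,y)\Big(\int_{y^+}^\infty G_s(2x-y)\,dx-y^+G_s(y)\Big)ds\,dy=\frac{a-c}2 .
\]
Here we used $2y^+=|y|+y$ and the symmetry $R(-s,-y)=R(s,y)$. Reflection in space changes the sign of $c$, so the right layer has mass $(a+c)/2$. Hence $2I_\pm=a-1\pm c$.

\subsection{The drift term}

It remains to show that, as $S\to\infty$,
\begin{equation}\label{e:drift}
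\int_0^S\!\!\int G_s'(x)Q(s,x)\,dx\,ds=-\frac c2+O(S^{-3/2}).
\end{equation}
By the definition of $Q$ and the semigroup property, the left-hand side is the integral of $R(r,y)$ against
\[
\int_0^SG'_{s+|s-r|}(y)\,ds=rG_r'(y)+\frac12\int_{|r|}^{2S}G_s'(y)\,ds+O(S^{-3/2}).
\]
The middle term is odd under $(r,y)\mapsto(-r,-y)$, so it does not contribute. Since $rG_r'(y)=-yG_r(y)$, we obtain \eqref{e:drift}.

\begin{thebibliography}{99}\small
\bibitem{BC} L.~Bertini and N.~Cancrini. The stochastic heat equation: Feynman--Kac formula and intermittence. \emph{J. Stat. Phys.} 78 (1995).
\bibitem{CS} I.~Corwin and H.~Shen. Open ASEP in the weakly asymmetric regime. \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem{DGR} A.~Dunlap, Y.~Gu and T.~Rosati. Invariant measures for the open KPZ equation: an analytic perspective. arXiv:2512.03328.
\bibitem{Evans} L.~C.~Evans. The perturbed test function method for viscosity solutions of nonlinear PDE. \emph{Proc. Roy. Soc. Edinburgh A} 111 (1989).
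\bibitem{GH} M.~Gerencs\'er and M.~Hairer. Singular SPDEs in domains with boundaries. \emph{Probab. Theory Related Fields} 173 (2019). Statements are quoted from arXiv:1702.06522.
\bibitem{GH2} M.~Gerencs\'er and M.~Hairer. Boundary renormalisation of SPDEs. arXiv:2110.03656.
\bibitem{GPS} P.~Gon\c calves, N.~Perkowski and M.~Simon. Derivation of the stochastic Burgers equation with Dirichlet boundary conditions from the WASEP. \emph{Ann. H. Lebesgue} 3 (2020).
\bibitem{GP} M.~Gubinelli and N.~Perkowski. The Hairer--Quastel universality result at stationarity. \emph{RIMS K\^oky\^uroku Bessatsu} B59 (2016).
\bibitem{Hai} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014).
\bibitem{HQ} M.~Hairer and J.~Quastel. A class of growth models rescaling to KPZ. \emph{Forum Math. Pi} 6 (2018).
\bibitem{HS} M.~Hairer and H.~Shen. A central limit theorem for the KPZ equation. \emph{Ann. Probab.} 45 (2017).
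\bibitem{HX} M.~Hairer and W.~Xu. Large scale limit of interface fluctuation models. \emph{Ann. Probab.} 47 (2019).
\bibitem{KWX} F.~Kong, H.~Wang and W.~Xu. Hairer--Quastel universality for KPZ: polynomial smoothing mechanisms, general nonlinearities and Poisson noise. arXiv:2403.06191.
\bibitem{KZ} F.~Kong and W.~Zhao. A frequency-independent bound on trigonometric polynomials of Gaussians and applications. \emph{J. Funct. Anal.} 288 (2025).
\bibitem{LSU} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov and N.~N.~Ural'tseva. \emph{Linear and quasilinear equations of parabolic type}. AMS, 1968.
\bibitem{Le} K.~L\^e. A stochastic sewing lemma and applications. \emph{Electron. J. Probab.} 25 (2020).
\bibitem{LOTT} P.~Linares, F.~Otto, M.~Tempelmayr and P.~Tsatsoulis. A diagram-free approach to the stochastic estimates in regularity structures. \emph{Invent. Math.} 237 (2024).
\bibitem{Mue} C.~Mueller. On the support of solutions to the heat equation with noise. \emph{Stochastics Stochastics Rep.} 37 (1991).
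\bibitem{Par} S.~Parekh. The KPZ limit of ASEP with boundary. \emph{Comm. Math. Phys.} 365 (2019).
\bibitem{Tang} Y.~Tang. An invariance principle of 1D KPZ with Robin boundary conditions. arXiv:2404.19215.
\bibitem{Walsh} J.~B.~Walsh. An introduction to stochastic partial differential equations. \emph{Lecture Notes in Math.} 1180, Springer, 1986.
\bibitem{Y23} K.~Yang. Hairer--Quastel universality in non-stationarity via energy solution theory. \emph{Electron. J. Probab.} 28 (2023).
\bibitem{Y26} K.~Yang. Half-space KPZ equation from a class of nonlinear SPDEs. arXiv:2609.40352.
\end{thebibliography}

\end{document}
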